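\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{theoremA}{Theorem A}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\M}{\mathrm{M}}
\newcommand{\TT}{\mathbf{T}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\ft}{\widehat}
\newcommand{\ov}{\overline}
\newcommand{\bt}{\beta_{\triangle}}

\begin{document}

\title{Gaussian minorants and the Abrikosov constant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This paper determines the Abrikosov constant, the least value of the ratio $\langle|\psi|^4\rangle/\langle|\psi|^2\rangle^2$ in the lowest Landau level, with no assumption on the arrangement of the vortices. It equals the value $1.1595952\ldots$ given by the triangular lattice. We show that every positive definite minorant of the Gaussian bounds this ratio from below, and then apply the sharp planar minorants of two recent preprints. Without that input we prove the lower bound $1.1593$. In complex dimensions $4$ and $12$ the constant is attained by the $E_8$ and Leech lattices, and it tends to $2$ as the dimension grows. Gaussian subordination extends the results to a large class of interactions. Applications to superconductors near the second critical field and to rapidly rotating Bose gases are given.
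\end{abstract}

\maketitle

\section{Introduction}

In this paper we use one-sided approximations of the Gaussian to solve Abrikosov's variational problem for vortex patterns. We follow the scheme of Carneiro and Littmann \cite{CL}: minorize the Gaussian by a function that touches it at prescribed radii, evaluate the minorant by an exact summation identity, and integrate over the width of the Gaussian. Here the summation identity comes from the symmetry of $\psi\otimes\psi$ under the exchange of its two factors.

\subsection{The extremal problem}
We identify $\C^n$ with $\R^{2n}$, write $z\cdot w=\sum z_jw_j$, and let $B_R$ be the ball of radius $R$ about the origin. The average of a function $f$ over $B_R$ is $\M_R(f)$, and $\M(f)=\lim_{R\to\infty}\M_R(f)$ when the limit exists. The {\it lowest Landau level} is the space
$$\LL=\big\{\psi(z)=f(z)\,e^{-\pi|z|^2/2};\ f:\C^n\to\C\text{ entire}\big\},$$
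and we put $\LL^p=\LL\cap L^p(\C^n)$. When $n=1$ the zeros of $\psi$ are called vortices.

No nonzero element of $\LL$ has constant modulus. The problem is to decide how close to constant the modulus can be over a large region, that is, to find the {\it Abrikosov constant}
\begin{equation}\label{def_beta}
\beta_n=\liminf_{R\to\infty}\ \inf_{0\neq\psi\in\LL^2}\ \frac{|B_R|\int_{\C^n}|\psi|^4}{\big(\int_{B_R}|\psi|^2\big)^2}.
\end{equation}
The Cauchy--Schwarz inequality gives $\beta_n\ge1$. Upper bounds come from lattices. Let $\sigma(z,w)={\rm Im}(z\cdot\ov w)$, and call a lattice $\Lambda\subset\C^n$ {\it symplectic} if it has covolume $1$ and $\sigma(\Lambda,\Lambda)\subset\Z$. To such a lattice corresponds a theta function $\psi_\Lambda\in\LL^\infty$, recalled in \S\ref{sec_lattice}, whose modulus is $\Lambda$-periodic and which satisfies
\begin{equation}\label{lattice_value}
\M\big(|\psi_\Lambda|^2\big)=1,\qquad \M\big(|\psi_\Lambda|^4\big)=\theta_\Lambda(1),\qquad\text{where}\quad\theta_\Lambda(\lambda)=\sum_{l\in\Lambda}e^{-\pi\lambda|l|^2}.
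\end{equation}
Every planar lattice of covolume $1$ is symplectic. For the triangular one we write $\psi_\triangle$ for $\psi_\Lambda$, and the value in \eqref{lattice_value} is
$$\bt=\sum_{j,k\in\Z}e^{-2\pi(j^2+jk+k^2)/\sqrt3}=1.1595952\ldots.$$

The planar problem goes back to Abrikosov's 1957 theory of type II superconductors \cite{Ab}. He proposed the square lattice, and Kleiner, Roth and Autler \cite{KRA} found that the triangular lattice does better. Its optimality {\it among lattices} follows from Montgomery's theorem on theta functions \cite{Mo}; see also \cite{ABN,NV}. The unrestricted constant, defined with various boundary conditions, governs the Ginzburg--Landau energy near the second critical field \cite{AS,FK,SS} and the energy of rapidly rotating condensates \cite{ABN,LSY,NR}. The equality $\beta_1=\bt$ is a long-standing conjecture; see \cite{ABN,BL,NR}. We know of no earlier explicit lower bound better than $\beta_1\ge1$. The quartic integral is not a sum over pairs of vortices, so theorems on optimal point configurations do not apply to it directly.

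\subsection{Minorants of the Gaussian}
We use the Fourier transform
$$\ft\varphi(a)=\int_{\C^n}\varphi(z)\,e^{2\pi i\sigma(z,a)}\dd z.$$
This is the usual transform on $\R^{2n}$ followed by a rotation, and the two agree on radial functions. For $\lambda>0$ let $G_\lambda(z)=e^{-\pi\lambda|z|^2}$. A continuous and integrable function $h:\R^{2n}\to\R$ is an {\it admissible minorant} of $G_\lambda$ if $h\le G_\lambda$ and $\ft h\ge0$ everywhere. Put
$$\ell_n(\lambda)=1+\sup\big\{\ft h(0)-h(0);\ h\text{ is an admissible minorant of }G_\lambda\big\}.$$
The supremum is the linear programming bound of Cohn and Kumar \cite{CK} for the Gaussian energy of point sets of density $1$. We quote the following result on its sharpness.

\begin{theoremA}
Let $n=1$, $4$ or $12$, and let $\Lambda_n\subset\R^{2n}$ be, respectively, the triangular, $E_8$ or Leech lattice of covolume $1$. Then $\ell_n(\lambda)=\theta_{\Lambda_n}(\lambda)$ for every $\lambda>0$.
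\end{theoremA}

For $n=4$ and $n=12$ the extremal minorants were constructed by Cohn, Kumar, Miller, Radchenko and Viazovska \cite{CKMRV}. For $n=1$ they are the sharp Gaussian minorants of the recent preprints of OpenAI \cite{O1,O2}, whose construction we have not rechecked. No property of these functions beyond Theorem A will be used.

The $E_8$ and Leech lattices are integral, and each has an isometry whose square is $-1$ (see \cite{CS}). Taking this isometry as multiplication by $i$, we regard them as symplectic lattices in $\C^4$ and $\C^{12}$.

\subsection{The Abrikosov constant}
Our first result solves the extremal problem in these three dimensions.

\begin{theorem}\label{Thm1}
Let $n\in\{1,4,12\}$. The following properties hold:
\begin{enumerate}
\item[(i)] We have $\beta_n=\theta_{\Lambda_n}(1)$. That is,
$$\beta_1=\bt=1.1595952\ldots,\qquad\beta_4=1.4557628\ldots,\qquad\beta_{12}=1.7996528\ldots.$$
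\item[(ii)] Every $\psi\in\LL^\infty$ satisfies
$$\liminf_{R\to\infty}\Big\{\M_R\big(|\psi|^4\big)-\theta_{\Lambda_n}(1)\,\M_R\big(|\psi|^2\big)^2\Big\}\ge0,$$
with equality for $\psi=\psi_{\Lambda_n}$.
\end{enumerate}
\end{theorem}

In particular, $\M(|\psi|^4)\ge\bt\,\M(|\psi|^2)^2$ on every flat two-dimensional torus and for every number of vortices. The next result does not depend on Theorem A.

\begin{theorem}\label{Thm2}
The following properties hold:
\begin{enumerate}
\item[(i)] We have $\displaystyle\beta_1\ge\frac{729493875}{629238720}>1.1593$.
\item[(ii)] Let $n\ge1$, and let $j_1<j_2<\cdots$ be the positive zeros of the Bessel function $J_n$. Then
\begin{equation}\label{Bessel_bound}
1+\frac{n}{4^{n-1}(n!)^2}\sum_{m=1}^\infty\frac{j_m^{2n-2}}{J_{n-1}(j_m)^2}\,\exp\left(-\frac{j_m^2}{4\,(n!)^{1/n}}\right)\ \le\ \beta_n\ \le\ 2.
\end{equation}
\item[(iii)] We have $\beta_n\to2$ as $n\to\infty$.
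\end{enumerate}
\end{theorem}

Part (i) can be checked by hand, and it already locates $\beta_1$ to within $3\cdot10^{-4}$. The value $2$ is that of a Gaussian random function. Part (iii) therefore says that random functions are asymptotically optimal in high dimensions.

The proofs rest on the fact that the function $e^{\pi|a|^2}|\ft\rho(a)|^2$, where $\rho=|\psi|^2$, is its own Fourier transform. It thus obeys the same linear constraints as the counting measure of a self-dual lattice. This self-duality is not new. It is Siebert's identity for the radar ambiguity function \cite{Si}, and its many-particle form is due to Haldane \cite{Ha}. Gao, Lanzetta, Ledwith, Wang and Khalaf \cite{GLLWK} have used positivity constraints in the lowest Landau level to bound quantum Hall energies numerically. What we add is that Gaussian minorants turn the self-duality into sharp bounds for Abrikosov's problem.

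\subsection{Gaussian subordination}
The quartic integral describes a contact interaction. To treat other interactions, let $\nu$ be a nonnegative Borel measure on $[0,\infty)$ such that
$$W(a)=\int_{[0,\infty)}e^{-\pi s|a|^2}\dd\nu(s)$$
is finite for $a\ne0$. We regard $W$ as the Fourier transform of a pair potential. The choice $\nu=\delta_0$ gives the contact interaction. The class also contains the Gaussians, the functions $|a|^{-t}$ with $t>0$ (Coulomb, logarithmic and Riesz potentials), and the functions $(|a|^2+m^2)^{-t}$ (Yukawa potentials).

We call $\psi\in\LL$ a {\it periodic state} if $|\psi|$ is periodic with respect to some lattice of full rank and $\M(|\psi|^2)=1$. Its energy, with a neutralizing background, is
\begin{equation}\label{def_energy}
E_\nu(\psi)=\sum_{a\ne0}W(a)\,|c_a|^2,\qquad\text{where}\quad c_a=\M\big(|\psi|^2\,e^{2\pi i\sigma(\cdot,a)}\big).
\end{equation}
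The coefficients $c_a$ vanish outside a lattice.

\begin{theorem}\label{Thm3}
Let $\nu$ be as above and let $\psi$ be a periodic state. The following properties hold:
\begin{enumerate}
\item[(i)] If $n\in\{1,4,12\}$, then $E_\nu(\psi)\ge E_\nu(\psi_{\Lambda_n})$.
\item[(ii)] If $n=1$ and the support of $\nu$ has an accumulation point in $[0,\infty)$, then equality holds only if $|\psi|$ is a translate of $|\psi_\Lambda|$ for some triangular lattice $\Lambda$ of covolume $1$.
\end{enumerate}
\end{theorem}

\noindent{\sc Remark:} Part (ii) covers the Coulomb, Riesz and Yukawa potentials, but not $\nu=\delta_0$. For the contact interaction we find the minimum, and we do not prove that the minimizer is unique.

\smallskip

In Section \ref{App} we obtain the leading term of the bulk Ginzburg--Landau energy at the second critical field, and that of the lowest energy of $N$ bosons with angular momentum between $N$ and $N^2$.

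\section{Gaussian minorants in the lowest Landau level}\label{Sec2}

\subsection{Magnetic translations}
Inner products are linear in the first variable. The space $\LL^2$ has the reproducing kernel
$$e_p(z)=\exp\big(\pi z\cdot\ov p-\tfrac\pi2|z|^2-\tfrac\pi2|p|^2\big),\qquad|e_p(z)|=e^{-\pi|z-p|^2/2}.$$
The functions $e_p$ span a dense subspace of $\LL^2$, and the orthogonal projection $\Pi:L^2\to\LL^2$ is given by $\Pi u(p)=\int u\,\ov{e_p}$. The {\it magnetic translations}
$$T_a\psi(z)=e^{i\pi\sigma(z,a)}\,\psi(z-a)$$
preserve $\LL$, are unitary on $\LL^2$, and satisfy $T_aT_b=e^{-i\pi\sigma(a,b)}T_{a+b}$. Evaluating $T_ae_p$ at $q$ we find
\begin{equation}\label{coef}
\langle T_ae_p,e_q\rangle=\langle e_p,e_q\rangle\,\exp\big(\pi q\cdot\ov a-\pi a\cdot\ov p-\tfrac\pi2|a|^2\big).
\end{equation}
We shall use the identities $2\pi i\sigma(z,a)=\pi z\cdot\ov a-\pi a\cdot\ov z$ and
\begin{equation}\label{gauss}
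\int_{\C^n}\exp\big(-\pi|z|^2+\pi u\cdot\ov z+\pi z\cdot\ov v\big)\dd z=e^{\pi u\cdot\ov v}.
\end{equation}
They give, for all $\psi,\phi\in\LL^2$,
\begin{equation}\label{toeplitz}
\int_{\C^n}\psi(z)\,\ov{\phi(z)}\,e^{2\pi i\sigma(z,a)}\dd z=e^{-\pi|a|^2/2}\,\langle T_a\psi,\phi\rangle.
\end{equation}
Indeed, by density it suffices to take $\psi=e_p$ and $\phi=e_q$, and then \eqref{toeplitz} follows from \eqref{coef} and from \eqref{gauss} with $u=q-a$ and $v=p+a$.

\subsection{The exchange identity}
For $\varphi\in L^1(\C^n)$ define a bounded operator on $\LL^2\otimes\LL^2$ by
$$\TT(\varphi)=\int_{\C^n}\varphi(a)\,T_a\otimes T_{-a}\dd a.$$
Let $X$ be the operator that exchanges the two factors.

\begin{lemma}\label{lem_exchange}
If $\varphi$ is even and $\varphi,\ft\varphi\in L^1$, then $\TT(\ft\varphi)=\TT(\varphi)X$. In particular, $\TT(\ft\varphi)$ and $\TT(\varphi)$ agree on symmetric tensors.
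\end{lemma}

\begin{proof}
Fix $p,p',q,q'\in\C^n$ and put $u=q-q'$ and $v=p-p'$. By \eqref{coef},
$$m_{p,p'}(a):=\big\langle T_ae_p\otimes T_{-a}e_{p'},\,e_q\otimes e_{q'}\big\rangle=\langle e_p,e_q\rangle\langle e_{p'},e_{q'}\rangle\,e^{\pi u\cdot\ov a-\pi a\cdot\ov v-\pi|a|^2}.$$
By \eqref{gauss}, the Fourier transform of the last factor at the point $b$ is
$$e^{\pi(u-b)\cdot(\ov b-\ov v)}=e^{-\pi u\cdot\ov v}\,e^{\pi u\cdot\ov b+\pi b\cdot\ov v-\pi|b|^2}.$$
Since $\langle e_p,e_q\rangle\langle e_{p'},e_{q'}\rangle\,e^{-\pi u\cdot\ov v}=\langle e_{p'},e_q\rangle\langle e_p,e_{q'}\rangle$, we get $\ft{m}_{p,p'}=m_{p',p}$. As $\varphi$ is even, Fubini's theorem gives $\int\ft\varphi\,m_{p,p'}=\int\varphi\,m_{p',p}$. Thus $\TT(\ft\varphi)$ and $\TT(\varphi)X$ have the same matrix coefficients on a total set.
\end{proof}

We call a radial, continuous and integrable function $F$ a {\it certificate} for $G_\lambda$ if
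\begin{equation}\label{def_cert}
F\ge0\qquad\text{and}\qquad F+\ft F=G_\lambda+\ft G_\lambda.
\end{equation}
Let $\gamma_n(\lambda)$ be the supremum of $F(0)$ over all certificates. The function $G_\lambda$ is itself a certificate, so $\gamma_n(\lambda)\ge1$.

\begin{lemma}\label{lem_cert}
The following properties hold:
\begin{enumerate}
\item[(i)] We have $\gamma_n(\lambda)\ge\ell_n(\lambda)$.
\item[(ii)] If $F$ is a certificate for $G_\lambda$, then $\TT(F)=\TT(G_\lambda)$ on symmetric tensors.
\item[(iii)] Let $s\ge0$ and let $F$ be a certificate for $G_{1+s}$. If $\psi\in\LL^2$ and $\rho=|\psi|^2$, then
\begin{equation}\label{key}
D_s(\rho):=\int_{\C^n}e^{-\pi s|a|^2}\,|\ft\rho(a)|^2\dd a=\int_{\C^n}F(a)\,e^{\pi|a|^2}\,|\ft\rho(a)|^2\dd a.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Let $h$ be an admissible minorant. Averaging over the orthogonal group, we may assume that $h$ is radial. Since $h$ is continuous and integrable and $\ft h\ge0$, the function $\ft h$ is integrable and has Fourier transform $h$. Hence $F=G_\lambda-h+\ft h$ is a certificate with $F(0)=1+\ft h(0)-h(0)$. This proves (i).

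On symmetric tensors, Lemma \ref{lem_exchange} gives $2\TT(F)=\TT(F+\ft F)=\TT(G_\lambda+\ft G_\lambda)=2\TT(G_\lambda)$, which is (ii). For (iii), apply (ii) to $\psi\otimes\psi$ and note that, by \eqref{toeplitz},
\[
\big\langle T_a\psi\otimes T_{-a}\psi,\,\psi\otimes\psi\big\rangle=|\langle T_a\psi,\psi\rangle|^2=e^{\pi|a|^2}|\ft\rho(a)|^2.\qedhere
\]
\end{proof}

\subsection{Low frequencies}
Both integrands in \eqref{key} are nonnegative, but small frequencies have weight $1$ on the left and weight $F(0)$ on the right. The next lemma extracts this gain. For a function $V$ on $\C^n$ we write $V_R(z)=V(z/R)$.

\begin{lemma}\label{lem_low}
Let $V\in L^2(\C^n)$ be real and nonzero. The following properties hold:
\begin{enumerate}
\item[(i)] Let $F$ be a certificate and let $0<\gamma<F(0)$. There is a function $\eta(R)$, tending to $0$ as $R\to\infty$, such that every $\rho\in L^2$ satisfies
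\begin{equation}\label{low1}
\left|\int\rho\,V_R\right|\le\|V_R\|_2\left\{\gamma^{-1/2}\left(\int F\,|\ft\rho|^2\right)^{1/2}+\eta(R)\,\|\rho\|_2\right\}.
\end{equation}
\item[(ii)] As $R\to\infty$ we have, uniformly for $\psi\in\LL^2$,
\begin{equation}\label{low2}
\left|\int|\psi|^2\,V_R\right|\le\big(\gamma_n(1)^{-1/2}+o(1)\big)\,\|V_R\|_2\,\|\psi\|_4^2.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $\delta>0$ such that $F\ge\gamma$ on $B_\delta$. Use Plancherel's identity, and apply the Cauchy--Schwarz inequality on $B_\delta$ and on its complement. This gives \eqref{low1} with
$$\eta(R)^2=\|V\|_2^{-2}\int_{|a|\ge\delta R}|\ft V(a)|^2\dd a.$$
If $\rho=|\psi|^2$ and $F$ is a certificate for $G_1$, then \eqref{key} gives $\int F|\ft\rho|^2\le\|\rho\|_2^2=\|\psi\|_4^4$. Since $\gamma$ may be taken arbitrarily close to $\gamma_n(1)$, we obtain \eqref{low2}.
\end{proof}

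\subsection{Bounded and periodic states}\label{sec_lattice}
The following lemma lets us pass from $\LL^\infty$ to $\LL^2$.

\begin{lemma}\label{lem_cut}
Let $\psi\in\LL^\infty$, let $\chi$ be a bounded measurable function that vanishes outside $B_1$, and put $\psi^R=\Pi(\chi_R\psi)\in\LL^2$. Then, for $p=2$ and $p=4$,
$$\|\psi^R-\chi_R\psi\|_p^p=o(|B_R|)$$
as $R\to\infty$. Moreover, $|\psi^R(z)|\le Ce^{-\pi(|z|-R)^2/4}$ for $|z|\ge R$, with $C$ independent of $R$.
\end{lemma}

\begin{proof}
The formula $\psi(z)=\int\psi\,\ov{e_z}$ remains true in $\LL^\infty$. For $z=0$ it is the mean value property, and the general case follows on replacing $\psi$ by $T_{-z}\psi$. Hence
$$|\psi^R(z)-\chi_R(z)\psi(z)|\le\|\psi\|_\infty\int e^{-\pi|y|^2/2}\,|\chi_R(z-y)-\chi_R(z)|\dd y.$$
By Minkowski's inequality, the $L^p$-norm of the right-hand side is at most
$$\|\psi\|_\infty\,R^{2n/p}\int e^{-\pi|y|^2/2}\,\|\chi(\cdot-y/R)-\chi\|_p\dd y,$$
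and the last integral tends to $0$ by dominated convergence. The pointwise bound follows from the Gaussian decay of $e_z$.
\end{proof}

Let $\psi$ be a periodic state. Apply \eqref{toeplitz} to $\psi^R$, with $\chi=\one_{B_1}$, divide by $|B_R|$, and let $R\to\infty$. We find that, for every $a\in\C^n$, the mean
\begin{equation}\label{def_A}
A(a):=\M\big(T_a\psi\cdot\ov\psi\big)=e^{\pi|a|^2/2}\,c_a
\end{equation}
exists. The Cauchy--Schwarz inequality gives $|A(a)|\le1$.

We now recall the classical lattice states. Let $\Lambda$ be a symplectic lattice with basis $l_1,\dots,l_{2n}$, and put
$$\varepsilon\Big(\sum k_il_i\Big)=(-1)^{\sum_{i<j}k_ik_j\,\sigma(l_i,l_j)}.$$
The operators $U_l=\varepsilon(l)T_l$ satisfy $U_lU_{l'}=U_{l+l'}$. The function $\sum_{l\in\Lambda}U_le_p$ lies in $\LL^\infty$ and is fixed by every $U_l$. By \eqref{coef}, its value at $p$ is $\sum_l\varepsilon(l)e^{-\pi|l|^2/2}e^{2\pi i\sigma(p,l)}$, a Fourier series in $p$ with constant term $1$. So the function is nonzero for some $p$, and we normalize it to obtain a periodic state $\psi_\Lambda$.

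The modulus of $\psi_\Lambda$ is $\Lambda$-periodic, and $\Lambda$ is its own dual with respect to $\sigma$. Hence
\begin{equation}\label{A_lattice}
A(a)=\varepsilon(a)\ \text{ if }a\in\Lambda,\qquad A(a)=0\ \text{ if }a\notin\Lambda.
\end{equation}
Together with \eqref{def_A} and Parseval's identity, this gives \eqref{lattice_value}.

\section{Proof of Theorem \ref{Thm1}}

Let $n\ge1$ be arbitrary for the moment. Taking $V=\one_{B_1}$ in \eqref{low2}, we see that $\beta_n\ge\gamma_n(1)$.

Now let $\psi\in\LL^\infty$, and form $\psi^R$ with $\chi=\one_{B_1}$. By Lemma \ref{lem_cut},
$$\frac1{|B_R|}\int_{\C^n}|\psi^R|^4=\M_R\big(|\psi|^4\big)+o(1)\qquad\text{and}\qquad\frac1{|B_R|}\int_{B_R}|\psi^R|^2=\M_R\big(|\psi|^2\big)+o(1).$$
For $\psi=\psi_\Lambda$ these relations and \eqref{lattice_value} give $\beta_n\le\theta_\Lambda(1)$. With Lemma \ref{lem_cert} (i), we have shown that
\begin{equation}\label{chain}
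\ell_n(1)\le\gamma_n(1)\le\beta_n\le\theta_\Lambda(1)
\end{equation}
for every symplectic lattice $\Lambda\subset\C^n$. For a general $\psi\in\LL^\infty$, the same relations and the definition \eqref{def_beta} give
\begin{equation}\label{bounded}
\liminf_{R\to\infty}\Big\{\M_R\big(|\psi|^4\big)-\beta_n\,\M_R\big(|\psi|^2\big)^2\Big\}\ge0.
\end{equation}

If $n\in\{1,4,12\}$ and $\Lambda=\Lambda_n$, the two ends of \eqref{chain} are equal by Theorem A. This proves part (i), and part (ii) follows from \eqref{bounded} and \eqref{lattice_value}. We also record that
\begin{equation}\label{gamma_sharp}
\gamma_1(1)=\bt.
\end{equation}

\section{Proof of Theorem \ref{Thm2}}

The inequalities \eqref{chain} were obtained without Theorem A. For the lower bounds it therefore suffices to exhibit certificates or admissible minorants.

\subsection{Proof of part {\rm (i)}}\label{sec_poly}
Let $L_m$ be the Laguerre polynomial of degree $m$. In the plane, $L_m(2\pi|z|^2)e^{-\pi|z|^2}$ is an eigenfunction of the Fourier transform with eigenvalue $(-1)^m$. Suppose that a polynomial $P=\sum p_mL_m$ is nonnegative on $[0,\infty)$, that $p_0>0$, and that $p_m=0$ for all even $m\ge2$. Then $p_0^{-1}P(2\pi|z|^2)e^{-\pi|z|^2}$ is a certificate for $G_1$, and so $\gamma_1(1)\ge P(0)/p_0$.

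We prescribe double zeros at the roots of $Q(v)=v^2-30v+165$ and take
$$P(v)=Q(v)^2\,\big(26795+6853\,v+737\,v^2+67\,v^3\big).$$
Clearly $P\ge0$ on $[0,\infty)$. We have
$$Q(v)^2=v^4-60v^3+1230v^2-9900v+27225\qquad\text{and}\qquad v^k=k!\sum_{m=0}^k(-1)^m\binom kmL_m(v).$$
From these we compute the following Laguerre coefficients:
$$\begin{array}{c|rrrr}
 &L_0&L_2&L_4&L_6\\\hline
Q^2&19449&1524&24&0\\
v\,Q^2&13485&-5100&-840&0\\
v^2Q^2&18090&-7830&4320&720\\
v^3Q^2&35190&-1710&28800&-7920
\end{array}$$
Combining the rows with weights $26795$, $6853$, $737$ and $67$ gives $p_2=p_4=p_6=0$ and $p_0=629238720$. Since $P(0)=27225\cdot26795=729493875$, part (i) follows.

\subsection{Proof of parts {\rm (ii)} and {\rm (iii)}}

\subsubsection{The lower bound}
We use the interpolation of \cite[Section 2]{CL}, with nodes at the zeros of $J_n$. This choice of nodes, and the positive definiteness of the resulting minorant, are due to Cohn and de Courcy-Ireland \cite{CdCI}. We include a short derivation from the formula in \cite{CL}.

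Put $\kappa=2\sqrt\pi\,(n!)^{1/(2n)}$ and $r_m=j_m/\kappa$, and let $\xi_{2m-1}=\xi_{2m}=r_m^2$. The Laguerre--P\'olya function
$$\Phi(u)=\prod_{j=1}^\infty\left(1-\frac u{\xi_j}\right)\qquad\text{satisfies}\qquad\Phi(x^2)=\Big(n!\,(\kappa x/2)^{-n}J_n(\kappa x)\Big)^2.$$
Let $Y_1,Y_2,\dots$ be independent exponential random variables with rates $\xi_1,\xi_2,\dots$, and let $S_k=\sum_{j>k}Y_j$. Then $1/\Phi(u)=\E\,e^{uS_0}$ for $u<0$. The interpolating function of \cite{CL} can be written as
$$\A(u)=e^{-\pi u}-\Phi(u)\,\E\big[e^{u(S_0-\pi)}\,\one_{S_0\le\pi}\big].$$
Put $h(z)=\A(|z|^2)$. Then $h\le G_1$, with equality when $|z|=r_m$, and $h(z)=O(|z|^{-2n-1})$ at infinity. By \cite[Section 2]{CL}, the function $x\mapsto\A(x^2)$ has exponential type at most $2\kappa$.

For $u<0$ we have $\A(u)=\Phi(u)\,\E[e^{u(S_0-\pi)}\one_{S_0>\pi}]$. Up to a null set, the event $\{S_0>\pi\}$ is the disjoint union of the events $\Omega_k=\{S_k\le\pi<S_{k-1}\}$, $k\ge1$. Since $Y_k$ is memoryless, the conditional law of $S_0-\pi$ given $\Omega_k$ is the law of $Y_1+\dots+Y_k$. Hence
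$$\A(u)=\sum_{k=1}^\infty\mathbb P(\Omega_k)\prod_{j>k}\left(1-\frac u{\xi_j}\right).$$
The series converges locally uniformly, so this holds for all $u\in\C$.

By \cite[Proposition 3.1]{CdCI}, each function $\prod_{m>k}(1-|z|^2/r_m^2)$, $k\ge0$, is positive definite on $\R^{2n+2}$, and hence on $\R^{2n}$. With $u=|z|^2$, every product in the series above is a product of two such functions. Thus $h$ is positive definite, and it is an admissible minorant of $G_1$.

The quadrature formula of Ben Ghanem and Frappier, in the form of \cite[Lemma 4.3]{CdCI}, applies to radial functions with this type and decay. It reads
$$\ft h(0)-h(0)=\frac n{4^{n-1}(n!)^2}\sum_{m=1}^\infty\frac{j_m^{2n-2}}{J_{n-1}(j_m)^2}\,\A(r_m^2).$$
Since $\A(r_m^2)=e^{-\pi r_m^2}$, the lower bound in \eqref{Bessel_bound} follows from \eqref{chain}. It is proved in \cite[Section 7]{CdCI} that the right-hand side above tends to $1$ as $n\to\infty$; this is the case $\alpha=\pi$, $\rho=1$ of that paper. Part (iii) will therefore follow from the upper bound.

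\subsubsection{The upper bound}
The functions $\psi_\alpha=(\pi^{|\alpha|}/\alpha!)^{1/2}z^\alpha e^{-\pi|z|^2/2}$ form an orthonormal basis of $\LL^2$. Let $\psi=\sum_{|\alpha|\le\pi R^2}g_\alpha\psi_\alpha$, where the $g_\alpha$ are independent standard complex Gaussian variables. Then $\psi(z)$ is a complex Gaussian variable with variance
$$K(z)=e^{-\pi|z|^2}\sum_{k\le\pi R^2}\frac{(\pi|z|^2)^k}{k!}\le1.$$
The integral of $K$ is the number of indices $\alpha$, which is $(1+o(1))|B_R|$. By the law of large numbers for Poisson variables, $K(Rz)\to1$ for $|z|<1$. Therefore
$$\E\int|\psi|^4=2\int K^2\le(2+o(1))\,|B_R|,\qquad\E\Big(\int_{B_R}|\psi|^2\Big)^2\ge\Big(\int_{B_R}K\Big)^2=(1+o(1))\,|B_R|^2.$$
For some realization of $\psi$, the quotient in \eqref{def_beta} is thus at most $2+o(1)$. This completes the proof.

\section{Proof of Theorem \ref{Thm3} - Gaussian subordination}

\subsection{Proof of part {\rm (i)}}
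Let $\psi$ be a periodic state, let $\rho=|\psi|^2$, and let $A$ be given by \eqref{def_A}. Since $A$ is bounded and vanishes outside a lattice, the function
$$\Theta_\psi(\lambda)=\sum_a|A(a)|^2\,e^{-\pi\lambda|a|^2}$$
is real analytic on $(0,\infty)$. We first show that
\begin{equation}\label{gaussian_case}
\Theta_\psi(1+s)\ge\gamma_n(1+s)\qquad\text{for all }s\ge0.
\end{equation}

Form $\psi^R$ with $\chi=\one_{B_1}$ and put $\rho^R=|\psi^R|^2$. Lemma \ref{lem_cut} gives $\|\rho^R-\rho\one_{B_R}\|_2^2=o(|B_R|)$. For real $f\in L^2$ we have $D_s(f)=\int f\,(w_s*f)$, where $w_s=s^{-n}G_{1/s}$ has integral $1$ and $w_0=\delta_0$. It follows that
$$\lim_{R\to\infty}\frac{D_s(\rho^R)}{|B_R|}=\M\big(\rho\,(w_s*\rho)\big)=\sum_ae^{-\pi s|a|^2}|c_a|^2=\Theta_\psi(1+s).$$
Let $F$ be a certificate for $G_{1+s}$ and let $0<\gamma<F(0)$. By \eqref{key} and \eqref{low1}, with $V=\one_{B_1}$,
$$\int_{B_R}\rho^R\le|B_R|^{1/2}\Big\{\gamma^{-1/2}D_s(\rho^R)^{1/2}+\eta(R)\,\|\rho^R\|_2\Big\}.$$
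Dividing by $|B_R|$ and letting $R\to\infty$, we get $\gamma\le\Theta_\psi(1+s)$. This proves \eqref{gaussian_case}.

If $n\in\{1,4,12\}$, then Lemma \ref{lem_cert} (i) and Theorem A give $\Theta_\psi(1+s)\ge\theta_{\Lambda_n}(1+s)$. The energies \eqref{def_energy} are finite, because $W$ is bounded away from the origin. By Tonelli's theorem and \eqref{A_lattice},
\begin{equation}\label{difference}
E_\nu(\psi)-E_\nu(\psi_{\Lambda_n})=\int_{[0,\infty)}\big\{\Theta_\psi(1+s)-\theta_{\Lambda_n}(1+s)\big\}\dd\nu(s)\ge0.
\end{equation}

\subsection{Proof of part {\rm (ii)}}
Let $n=1$ and suppose that equality holds in \eqref{difference}. The integrand is continuous and nonnegative, so it vanishes on the support of $\nu$. By analyticity, $\Theta_\psi=\theta_{\Lambda_1}$ identically. Comparing coefficients we get
\begin{equation}\label{shells}
\sum_{|a|=r}|A(a)|^2=\#\{l\in\Lambda_1;\ |l|=r\}\qquad\text{for every }r\ge0.
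\end{equation}

By \eqref{def_A}, the pairing $(u,v)\mapsto\M(u\ov v)$ is defined on the span of the functions $v_a=T_a\psi$. We work in the associated inner product space, modulo null vectors. The operators $T_a$ act on it isometrically, each $v_a$ is a unit vector, and
$$\langle v_a,v_0\rangle=A(a),\qquad|\langle v_a,v_b\rangle|=|A(a-b)|.$$

Let $r_0$ be the minimal distance of $\Lambda_1$. Rotation by $\pi/3$ partitions the circle $|a|=r_0$ into vertex sets of regular hexagons. Let $H_1,\dots,H_k$ be those on which $A$ is not identically zero. If $a$ and $b$ lie in different hexagons, then $|a-b|^2/r_0^2$ belongs to $(0,4]\setminus\{1,3,4\}$. No vector of $\Lambda_1$ has such a length, so $v_a\perp v_b$ by \eqref{shells}. Bessel's inequality now gives
$$\sum_{i=1}^k|A(b_i)|^2\le1\qquad\text{for every }(b_1,\dots,b_k)\in H_1\times\dots\times H_k.$$
By \eqref{shells} with $r=r_0$, the average of the left-hand side over all such choices is exactly $1$. Thus equality holds for every choice, which means that
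$$v_0=\sum_{i=1}^k\ov{A(b_i)}\,v_{b_i}.$$

Varying only $b_1$, we see that $\ov{A(b)}\,v_b$ is the same nonzero vector for all $b\in H_1$. Hence $|A(b-b')|=1$ for $b,b'\in H_1$. Every element of $H_1$ is a difference of two elements of $H_1$. So $v_l=A(l)\,v_0$, with $|A(l)|=1$, for all $l\in H_1$, and therefore for all $l$ in the triangular lattice $\Lambda$ generated by $H_1$. By \eqref{shells}, $A$ vanishes outside $\Lambda$.

Finally, $U_lv_0=\varepsilon(l)A(l)\,v_0$, so $l\mapsto\varepsilon(l)A(l)$ is a character of $\Lambda$. Write it as $e^{2\pi i\sigma(z_0,l)}$ with $z_0\in\C$. By \eqref{def_A} and \eqref{A_lattice}, the functions $|\psi|^2$ and $|\psi_\Lambda(\cdot-z_0)|^2$ have the same Fourier coefficients. This completes the proof.

\section{Applications}\label{App}

Throughout this section $n=1$. Theorem A enters only through \eqref{gamma_sharp}, in the lower bounds. Without it, the same proofs give the lower bounds with $1.1593$ in place of $\bt$, by \S\ref{sec_poly}.

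\subsection{Superconductors near the second critical field}
Write $z=x+iy$ and $\nabla_{\!\mathbf A}=\nabla-i\pi(-y,x)$. For $0<b<1$ consider the reduced Ginzburg--Landau functional and its ground state energy per unit area,
$$\mathcal G_b(u)=\int\Big\{\frac b{2\pi}\,|\nabla_{\!\mathbf A}u|^2-|u|^2+\frac12|u|^4\Big\},\qquad g(b)=\lim_{R\to\infty}\frac1{R^2}\,\inf\big\{\mathcal G_b(u);\ u\in H^1_0\big((0,R)^2\big)\big\}.$$
The limit exists. It describes the bulk energy of a strongly type II superconductor in a field equal to $b$ times the second critical field \cite{FK,SS}. The quotient $g(b)/(1-b)^2$ is known to tend to a constant in $[-\frac12,0)$ as $b\to1^-$; see \cite{AS,FK}. We now identify this constant.

\begin{theorem}\label{Thm_GL}
We have
$$\lim_{b\to1^-}\frac{g(b)}{(1-b)^2}=-\frac1{2\bt}=-0.43118\ldots.$$
\end{theorem}

\begin{proof}
The reduction to the lowest Landau level is standard (compare \cite{AS,FK}). Put $\epsilon=1-b$ and
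$$\Q(u)=\frac1{2\pi}\|\nabla_{\!\mathbf A}u\|_2^2-\|u\|_2^2=\frac1{2\pi}\big\|(2\partial_{\bar z}+\pi z)u\big\|_2^2,$$
so that $\mathcal G_b(u)=b\,\Q(u)-\epsilon\|u\|_2^2+\frac12\|u\|_4^4$. On $L^2(\C)$ the form $\Q$ has spectrum $\{0,2,4,\dots\}$ and kernel $\LL^2$. Hence $u^\perp=u-\Pi u$ satisfies $\|u^\perp\|_2^2\le\frac12\Q(u)$ and $\|\nabla_{\!\mathbf A}u^\perp\|_2^2\le3\pi\Q(u)$. By the diamagnetic and Sobolev inequalities,
\begin{equation}\label{perp}
\|u^\perp\|_2^2+\|u^\perp\|_4^2\le C\,\Q(u).
\end{equation}

\noindent{\it Upper bound.} Take $u=t\chi\psi_\triangle$, where $\chi$ is a real cutoff with bounded gradient that equals $1$ at distance more than $1$ from the boundary of the square. Then $\Q(u)=\frac{t^2}{2\pi}\int|\nabla\chi|^2|\psi_\triangle|^2=O(R)$. Hence $g(b)\le-\epsilon t^2+\frac12\bt t^4$, and the choice $t^2=\epsilon/\bt$ gives $g(b)\le-\epsilon^2/(2\bt)$.

\smallskip

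\noindent{\it Lower bound.} Here $o(1)$ refers to $\epsilon\to0$ and is uniform in $u$ and $R$. Tile the plane with squares of side $\epsilon^{-3/4}$, and enlarge each of them by a margin of width $\epsilon^{-5/8}$. The enlarged squares $Q_j$ have area $S=(1+o(1))\,\epsilon^{-3/2}$. Choose smooth real functions $\chi_j$ supported in $Q_j$, with $\sum\chi_j^2=1$ and $\sum|\nabla\chi_j|^2\le C\epsilon^{5/4}$. The IMS localization formula and the inequality $\sum\chi_j^4\le1$ give
\begin{equation}\label{IMS}
\mathcal G_b(u)\ge\sum_j\Big\{b\,\Q(\chi_ju)-\epsilon'\|\chi_ju\|_2^2+\tfrac12\|\chi_ju\|_4^4\Big\},\qquad\epsilon'=\epsilon+C\epsilon^{5/4}.
\end{equation}

Consider a negative term of this sum, and write $v=\chi_ju$ and $Y=\|v\|_4^2$. Since $\|v\|_2^2\le S^{1/2}Y$, we have $b\,\Q(v)\le\epsilon'S^{1/2}Y=o(Y)$. By \eqref{perp}, $\|v^\perp\|_2^2=o(Y)$ and $\|\Pi v\|_4^2\le(1+o(1))Y$. After a magnetic translation we may apply \eqref{low2} to $\Pi v$, with $V$ the indicator function of a square. Using \eqref{gamma_sharp} we obtain
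$$\|v\|_2^2\le\Big(\|\Pi v\|_{L^2(Q_j)}+\|v^\perp\|_2\Big)^2\le\big(\bt^{-1/2}+o(1)\big)\,S^{1/2}\,Y.$$
The term in question is therefore at least
$$-\epsilon'\big(\bt^{-1/2}+o(1)\big)S^{1/2}Y+\tfrac12Y^2\ \ge\ -(1+o(1))\,\frac{\epsilon^2S}{2\bt}.$$
At most $(R\epsilon^{3/4}+4)^2$ terms in \eqref{IMS} are nonzero. Letting $R\to\infty$ gives $g(b)\ge-(1+o(1))\,\epsilon^2/(2\bt)$.
\end{proof}

\subsection{Rapidly rotating bosons}
A state of $N\ge2$ bosons in the lowest Landau level is a symmetric unit vector $\Psi\in(\LL^2)^{\otimes N}$. Its contact energy is
$$I_N(\Psi)=\binom N2\int|\Psi(z,z,z_3,\dots,z_N)|^2\dd z\dd z_3\cdots\mathrm dz_N.$$
The state has angular momentum $L$ if its entire part is a homogeneous polynomial of degree $L$. Let $I(N,L)$ be the minimum of $I_N$ over such states. The graph of $L\mapsto I(N,L)$ is known as the {\it yrast line}.

Lieb, Seiringer and Yngvason \cite{LSY} justified the mean-field approximation for $L=o(N^2)$. Aftalion, Blanc and Nier \cite{ABN} bounded the mean-field energy from above using the triangular lattice, and Nguyen and Rougerie \cite{NR} expressed its leading term through the Abrikosov constant. The exchange identity gives the constant directly in the $N$-body problem.

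\begin{theorem}\label{Thm_yrast}
If $L/N\to\infty$ and $L/N^2\to0$, then
$$I(N,L)=\Big(\frac{2\bt}9+o(1)\Big)\frac{N^3}L.$$
\end{theorem}

\begin{proof}
Let $V(z)=\max(1-|z|^2,0)$ and write $m=\pi R^2$. Then
\begin{equation}\label{TF}
\int V_R=\frac m2,\qquad\int V_R^2=\frac m3,\qquad\int\pi|z|^2\,V_R=\frac{m^2}6.
\end{equation}
For the normalized monomial $\psi_k\in\LL^2$ of degree $k$ we have
\begin{equation}\label{moments}
\int\pi|z|^2\,|\psi_k|^2=k+1,\qquad\int\pi^2|z|^4\,|\psi_k|^2=(k+1)(k+2).
\end{equation}

\noindent{\it Lower bound.} By \eqref{toeplitz} and Plancherel's identity, $\int|\Xi(z,z)|^2\dd z=\langle\TT(G_1)\Xi,\Xi\rangle$ when $\Xi$ is a finite sum of elementary tensors. This extends to all $\Xi\in\LL^2\otimes\LL^2$, since convergence in that space implies pointwise convergence.

Let $\Psi$ have angular momentum $L$, and let $\rho$ be its one-particle density, normalized by $\int\rho=N$. By \eqref{moments}, $\int\pi|z|^2\rho=L+N$. Let $F$ be a certificate for $G_1$ with $F(0)\ge1$, so that $\int F=2-F(0)\le1$. Write $T_a^{(j)}$ for $T_a$ acting on the $j$-th variable. We apply Lemma \ref{lem_cert} (ii) to each pair of variables and complete the square, as in Onsager's lemma:
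$$2I_N(\Psi)=\int F(a)\sum_{i\ne j}\big\langle T_a^{(i)}T_{-a}^{(j)}\Psi,\Psi\big\rangle\dd a=\int F(a)\,\bigg\{\Big\|\sum_jT_{-a}^{(j)}\Psi\Big\|^2-N\bigg\}\dd a.$$
By the Cauchy--Schwarz inequality and \eqref{toeplitz}, the squared norm is at least $e^{\pi|a|^2}|\ft\rho(a)|^2$. Hence
$$2I_N(\Psi)+N\ge\int F(a)\,e^{\pi|a|^2}\,|\ft\rho(a)|^2\dd a.$$
The case $F=G_1$ shows that $2I_N(\Psi)+N\ge\|\rho\|_2^2$. Inserting both bounds in \eqref{low1} and using \eqref{gamma_sharp}, we get
$$\int\rho\,V_R\le\big(\bt^{-1/2}+o(1)\big)\,\big(2I_N(\Psi)+N\big)^{1/2}\,(m/3)^{1/2}$$
as $R\to\infty$, uniformly in $N$ and $\Psi$. Choose $m=3(L+N)/N$, which tends to infinity. The left-hand side is at least $N-(L+N)/m=2N/3$. Therefore
$$2I_N(\Psi)+N\ge(\bt-o(1))\,\frac{4N^3}{9(L+N)}.$$
Since $N=o(L)$ and $N=o(N^3/L)$, this is the required lower bound.

\smallskip

\noindent{\it Upper bound.} We first recall that $I(N,L)$ is nonincreasing in $L$. Choose unitary coordinates on $\C^N$ whose first member is $Z=N^{-1/2}\sum z_j$. The space $(\LL^2)^{\otimes N}$ factors accordingly, and both $I_N$ and the permutations act only on the remaining coordinates. We may thus take a minimizer whose entire part is a power of $Z$ times a polynomial in those coordinates. Multiplying it by $Z$ and normalizing raises $L$ by $1$ and preserves the energy.

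We now use trial states of the kind introduced in \cite{ABN}. Fix $0<\delta<1$ and put $m=3(1-\delta)L/N$. Let $\phi$ be the function $\Pi(V_R^{1/2}\psi_\triangle)$, normalized in $L^2$. By Lemma \ref{lem_cut}, the periodicity of $|\psi_\triangle|$ and \eqref{TF},
$$\int|\phi|^4\sim\frac{4\bt}{3m},\qquad\int\pi|z|^2\,|\phi|^2\sim\frac m3,\qquad\int|z|^4\,|\phi|^2=O(m^2).$$
In the state $\phi^{\otimes N}$ the angular momentum is a sum of $N$ independent random variables. By \eqref{moments} it has mean $(1-\delta+o(1))L$ and variance $O(L^2/N)$. Our hypotheses force $N\to\infty$, so it is at most $L$ with probability $1-o(1)$.

The form $I_N$ is nonnegative and does not couple different angular momenta. By the monotonicity just proved,
$$(1-o(1))\,I(N,L)\le I_N\big(\phi^{\otimes N}\big)=\binom N2\int|\phi|^4=(1+o(1))\,\frac{2\bt\,N^3}{9(1-\delta)L}.$$
Letting $\delta\to0$ completes the proof.
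\end{proof}

\begin{thebibliography}{99}

\bibitem{Ab} A. A. Abrikosov, On the magnetic properties of superconductors of the second group, Soviet Phys. JETP 5 (1957), 1174--1182.

\bibitem{ABN} A. Aftalion, X. Blanc and F. Nier, Lowest Landau level functional and Bargmann spaces for Bose--Einstein condensates, J. Funct. Anal. 241 (2006), 661--702.

\bibitem{AS} A. Aftalion and S. Serfaty, Lowest Landau level approach in superconductivity for the Abrikosov lattice close to $H_{c_2}$, Selecta Math. 13 (2007), 183--202.

\bibitem{BL} X. Blanc and M. Lewin, The crystallization conjecture: a review, EMS Surv. Math. Sci. 2 (2015), 255--306.

\bibitem{CL} E. Carneiro and F. Littmann, Extremal functions in de Branges and Euclidean spaces II, Amer. J. Math. 139 (2017), 525--566.

\bibitem{CdCI} H. Cohn and M. de Courcy-Ireland, The Gaussian core model in high dimensions, Duke Math. J. 167 (2018), 2417--2455; arXiv:1603.09684.

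\bibitem{CK} H. Cohn and A. Kumar, Universally optimal distribution of points on spheres, J. Amer. Math. Soc. 20 (2007), 99--148.

\bibitem{CKMRV} H. Cohn, A. Kumar, S. D. Miller, D. Radchenko and M. Viazovska, Universal optimality of the $E_8$ and Leech lattices and interpolation formulas, Ann. of Math. 196 (2022), 983--1082.

\bibitem{CS} J. H. Conway and N. J. A. Sloane, {\it Sphere Packings, Lattices and Groups}, third edition, Springer, New York, 1999.

\bibitem{FK} S. Fournais and A. Kachmar, The ground state energy of the three dimensional Ginzburg--Landau functional. Part I: Bulk regime, Comm. Partial Differential Equations 38 (2013), 339--383.

\bibitem{GLLWK} Q. Gao, R. A. Lanzetta, P. Ledwith, J. Wang and E. Khalaf, Bootstrapping the quantum Hall problem, preprint, 2024.

\bibitem{Ha} F. D. M. Haldane, Self-duality and long-wavelength behavior of the Landau-level guiding-center structure function, and the shear modulus of fractional quantum Hall fluids, preprint, 2011.

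\bibitem{LSY} E. H. Lieb, R. Seiringer and J. Yngvason, Yrast line of a rapidly rotating Bose gas: Gross--Pitaevskii regime, Phys. Rev. A 79 (2009), 063626.

\bibitem{Mo} H. L. Montgomery, Minimal theta functions, Glasgow Math. J. 30 (1988), 75--85.

\bibitem{NR} D.-T. Nguyen and N. Rougerie, Thomas--Fermi profile of a fast rotating Bose--Einstein condensate, Pure Appl. Anal. 4 (2022).

\bibitem{NV} S. Nonnenmacher and A. Voros, Chaotic eigenfunctions in phase space, J. Stat. Phys. 92 (1998), 431--518.

\bibitem{O1} OpenAI, Universal optimality of the triangular lattice, preprint, September 23, 2026, \texttt{github.com/openai/math}.

\bibitem{O2} OpenAI, An atomic certificate for triangular-lattice universal optimality, preprint, September 26, 2026, \texttt{github.com/openai/math}.

\bibitem{SS} E. Sandier and S. Serfaty, The decrease of bulk-superconductivity close to the second critical field in the Ginzburg--Landau model, SIAM J. Math. Anal. 34 (2003), 939--956.

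\bibitem{Si} W. M. Siebert, Studies of Woodward's uncertainty function, Quarterly Progress Report, MIT Research Laboratory of Electronics, 1958.

\end{thebibliography}

\end{document}
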